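\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Pj}{\mathbb P}
\newcommand{\Bn}{\{\pm1\}^n}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\KL}{\mathcal D_{\mathrm{KL}}}
\newcommand{\an}[1]{\langle #1\rangle}
\newcommand{\ve}[1]{\lVert #1\rVert}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\sgn}{sign}

\title{A sweep of Glauber dynamics in polylogarithmic parallel time}
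\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that $n$ consecutive steps of Glauber dynamics on $\Bn$ can be
simulated to total variation error $\ep$ in $\polylog(n/\ep)$ parallel time
with $\poly(n)$ processors, provided that the Hessian of the Hamiltonian is
bounded and varies slowly. No mixing assumption is needed. The result covers
(1) every Ising model whose interaction matrix has bounded operator norm, and
(2) the mixed $p$-spin model at every fixed temperature. In particular, the
high-temperature mixed $p$-spin model can be sampled in total variation in
$\polylog(n/\ep)$ parallel time. The previous bounds were
$\widetilde O(n^{1/2})$, due to Lee, and $\widetilde O(n^{1/3})$, due to Anari,
Das and Haqi. Our main tool is a Hubbard--Stratonovich transform for
polynomials of arbitrary degree.
\end{abstract}

\section{Introduction}

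Let $\mu(x)\propto e^{H(x)}$ be a distribution on $\Bn$, where $H$ is a
multilinear polynomial. The standard way to sample from $\mu$ is Glauber
dynamics, which repeatedly redraws one random spin given the others. For many
models it mixes after $O(\log n)$ \emph{sweeps} of $n$ steps. However, each
step uses the outcome of the previous ones, so a direct implementation needs
time $n$ per sweep however many processors are available. We ask whether a
whole sweep can be carried out in polylogarithmic time.

Lee \cite{Lee23} studied the parallelisation of Glauber dynamics for two
families. The \textbf{Ising model} with symmetric interaction matrix $J$ and
external field $h$ is
$\mu_{J,h}(x)\propto\exp(\frac12\an{x,Jx}+\an{h,x})$. The
\textbf{mixed $p$-spin model} $\mu_{\beta,g,h}$ has Hamiltonian
\begin{equation}\label{e:pspin}
H_{\beta,g,h}(x)=\sum_{p\ge2}\frac{\beta_p\sqrt{p!}}{n^{(p-1)/2}}
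\sum_{i_1<\dots<i_p}g_{i_1,\dots,i_p}x_{i_1}\cdots x_{i_p}+\an{h,x},
\end{equation}
where $\beta_p\ge0$ and the entries of $g$ are independent standard Gaussians.
At high temperature, Lee sampled from $\mu_{\beta,g,h}$ in parallel time
$\widetilde O(n^{1/2})$, by resampling $n^{1/2}$ spins at once from a product
proposal. Anari, Das and Haqi \cite{ADH26} resampled $n^{2/3}$ spins from an
Ising proposal and obtained $\widetilde O(n^{1/3})$ for finite mixtures. Beyond
that block size, the cubic part of the Hamiltonian fluctuates too much to be
corrected by rejection.

We handle interactions of all degrees at once, which lets us perform
$n/\polylog(n/\ep)$ updates at a time. Moreover, we simulate the single-site
chain itself. Every bound on its mixing time, however it is proved, therefore
gives a parallel sampler.

\subsection{Main results}

\begin{df}\label{d:regular}
Let $L\ge1$. A real multilinear polynomial $H$ in $n$ variables is
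\textbf{$L$-regular} if, for all $x\in\Bn$ and all $y\in\CC^n$ with
$\ve y\le\sqrt n/L$,
\[
\ve{\nabla^2H(x)}\le L
\qquad\text{and}\qquad
\ve{\nabla^2H(x+y)-\nabla^2H(x)}\le L\ve y/\sqrt n .
\]
\end{df}

Here $\ve\cdot$ is the Euclidean or the operator norm. The constant $L$ need
not be small, and the external field is unrestricted. The \emph{trajectory} of
Glauber dynamics is the list of updated sites together with their new spins.
Section~\ref{s:model} specifies the model of computation.

\begin{thm}[A sweep takes polylogarithmic time]\label{t:main}
Let $H$ be $L$-regular, $x_0\in\Bn$, $N\ge1$ and $\ep\in(0,\frac12)$. Given
query access to $H$, Algorithm~\ref{a:main} has output within total variation
(TV) distance $\ep$ of the trajectory of $N$ steps of Glauber dynamics from
$x_0$. It always runs in time
\[
\Big(1+\frac{L^2N}{n}\Big)\polylog\Big(\frac{nN}{\ep}\Big)
\]
on $\poly(n)$ processors. If $H$ has degree at most a constant $P\ge2$ and is
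given by its coefficients, then $O(n^{P+\gamma})$ processors suffice for any
fixed $\gamma>0$, with the power of the logarithm depending on $\gamma$.
\end{thm}

For a dense polynomial of degree $P$, a sequential sweep uses $\Theta(n^P)$
operations. So for bounded $L$ and $N\ge n$, the total work is within a factor
$n^\gamma\polylog(nN/\ep)$ of the sequential work.

\begin{algorithm}[ht]
\caption{Parallel Glauber dynamics}\label{a:main}
\begin{algorithmic}[1]
\State \textbf{Input:} $H$, $L$, $x_0$, $N$, $\ep$. Set $x\gets x_0$ and choose
  $\ell,m,k$ by \eqref{e:params}.
\State If $k<\ell$, perform the $N$ steps one at a time and stop.
\While{fewer than $N$ steps have been made}
  \State Fail if $8(\lceil N/k\rceil+\ell)$ iterations have already been completed.
  \State Draw independent uniform sites $i_0,\dots,i_{k-1}$.
  \State Join steps $s,t$ if $i_s=i_t$ or
    $|\partial_{i_s}\partial_{i_t}H(x)|>\ell^{-12}$.\label{st:graph}
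  \State Find the largest $k'\le k$ such that the graph on $\{0,\dots,k'-1\}$
    has components of size $\le m$.
  \State Draw independent offsets $\zeta_0,\dots,\zeta_{k'-1}$ as in
    Lemma~\ref{l:noise}.
  \State Get $(u,w)$ from Algorithm~\ref{a:hs}, with $\nu,F$ from \eqref{e:nu},
    \eqref{e:F}, $\kappa=3m$ and $R=\ell^2\sqrt k$.
  \State Record the new spin $x_{i_t}+u_t$ for every step $t<k'$. Then apply
    these steps to $x$.
  \State If $k'<k$, perform and record one ordinary Glauber update at site $i_{k'}$.
\EndWhile
\State \textbf{Output:} the first $N$ recorded steps.
\end{algorithmic}
\end{algorithm}

The proof has two parts. In Section~\ref{s:hs} we sample from
$e^{F(v)}\nu(dv)$, where $\nu$ is a simple measure and $F$ is a polynomial of
inverse polylogarithmic strength. The values of $F$ may still be nearly as
large as the dimension. We draw Gaussian observations $z_1,\dots,z_m$ of $v$,
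one after another. The mean of $z_j$ is shifted so that, in the joint density,
one occurrence of $v$ in each term is replaced by $z_j$. The shift creates new
terms, but these are of second order in the strength. After
$m=O(\log n/\log\log n)$ observations, the dependence on $v$ has essentially
disappeared from the interaction. Then $v$ given $z$ and $z$ given $v$ are both
easy to sample, and alternating between them mixes in logarithmically many steps.

In Section~\ref{s:sim} we put the law of $n/(L^2\polylog(nN/\ep))$ consecutive
updates into this form. The few strong interactions among these updates form
small clusters, which become part of $\nu$. The remaining interactions are
absorbed by a Gaussian component of the update noise. This makes their
likelihood ratio the exponential of a polynomial.

We give two applications. The Sherrington--Kirkpatrick (SK) model at inverse
temperature $\beta$ is the Ising model with independent
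$J_{ij}\sim\cN(0,\beta^2/n)$ for $i<j$ and zero diagonal.

\begin{thm}[Ising models]\label{t:ising}
Fix $\gamma>0$. For every $J$ and $h$, $N$ steps of Glauber dynamics for
$\mu_{J,h}$ can be simulated to TV error $\ep$ in time
$(1+(1+\ve J^2)N/n)\polylog(nN/\ep)$ on $O(n^{2+\gamma})$ processors. With as
many processors, $\mu_{J,h}$ can be sampled to TV error $\ep$ in time
$\polylog(n/\ep)$ in each of the following cases:
\begin{enumerate}
\item $0\preceq J\preceq(1-c)I$ for a fixed $c>0$;
\item with probability $1-o(1)$, the SK model with fixed $\beta<\frac12$ and any $h$;
\item with probability $1-o(1)$, the SK model with fixed $\beta<1$ and $h=0$.
\end{enumerate}
\end{thm}

Cases 2 and 3 use the mixing bounds in the recent preprints \cite{Wan26} and
\cite{Ope26}, respectively. Nothing else in this paper depends on them.

\begin{thm}[Mixed $p$-spin models]\label{t:pspin}
Consider the model \eqref{e:pspin}.
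\begin{enumerate}
\item Suppose that $\sum_p\beta_p\varrho^p<\infty$ for some $\varrho>1$. With
probability at least $1-e^{-n}$ over $g$, for every $h$ and every starting
state, $N$ steps of Glauber dynamics can be simulated to TV error $\ep$ in time
$O_\beta((1+N/n)\polylog(nN/\ep))$.
\item There is an absolute constant $A>0$ with the following property. Suppose
that $\sum_p\sqrt{p^3\ln p}\,\beta_p\le A$ and
$D(\beta):=\sum_p\sqrt{2^pp^3\ln p}\,\beta_p<\infty$. With probability
$1-e^{-\Omega(n)}$ over $g$, for every $\ep\in(0,\frac12)$, the measure
$\mu_{\beta,g,h}$ can be sampled to TV error $\ep$ in time
$O_{D(\beta)}(\polylog(n/\ep))$.
\end{enumerate}
Both algorithms use query access to $H_{\beta,g,h}$ and $\poly(n)$ processors.
If $\beta_p=0$ for $p>P$, they can be run from the coefficients on
$O(n^{P+\gamma})$ processors, for any fixed $\gamma>0$.
\end{thm}

The hypotheses of part 2 are those of \cite[Theorem 1.3]{Lee23}. We remove the
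factor $\sqrt n$ from the running time there, and also the dependence on $\ep$
from the number of processors. The restriction to high temperature comes only
from the available mixing bound. By part 1, the conclusion holds at any
temperature where Glauber dynamics mixes in $n\polylog n$ steps.

The powers of the logarithm are large, and we have not optimised them. We do
not know whether the second condition in Definition~\ref{d:regular} can be
dropped. It is automatic for Ising models, but it excludes sparse interactions
of degree three or more with coefficients of constant size.

\subsection{Related work}

\subsubsection{Parallel algorithms for discrete sampling}

The closest works are \cite{Lee23,ADH26}, discussed above. The latter also
gives a polylogarithmic-time algorithm at high temperature and zero field. Its
guarantee is in normalised Wasserstein distance, for errors above a threshold
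$\ep_n=o(1)$, and does not control the TV distance.

Chen, Liu, Yin and Zhang \cite{CLYZ25} sample Ising models under the spectral
condition in $\polylog(n/\ep)$ time with $\poly(n/\ep)$ work. Thus the running
time in case 1 of Theorem~\ref{t:ising} is due to them, and we include that
case for its processor bound. For the SK model their condition means
$\beta<\frac14$. A sequential TV sampler for all $\beta<1$ at zero field is
given in \cite{LSS26}.

Liu and Yin \cite{LY22} simulate single-site dynamics exactly, with a time per
sweep governed by a norm of the Dobrushin influence matrix. This is very
effective for sparse models. It does not see cancellations between
interactions, and the norm is of order $\sqrt n$ for the SK model; see also
\cite[Appendix A]{Lee23}. Other parallel samplers \cite{ACV24,AGR24} assume a
counting oracle, which we do not have.

\subsubsection{Gaussian auxiliary variables}

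The Hubbard--Stratonovich transform \cite{Hub59} linearises a quadratic
Hamiltonian. Bauerschmidt and Bodineau \cite{BB19} used the log-concavity of
the resulting auxiliary field at high temperature. Alternating between the
spins and a Gaussian field appears in \cite{MS10}, and as the proximal sampler
or restricted Gaussian dynamics in \cite{LST21,CE22,CLYZ25}.
Algorithm~\ref{a:hs} follows this pattern, and its mixing analysis is a
transport argument in the spirit of \cite{Mar13}. The new ingredient is the
construction of the auxiliary variables for interactions of higher degree.

In Section~\ref{s:sim} we use the representation of the logistic law as a
Gaussian scale mixture \cite{AM74}, which is a standard device in Bayesian
regression \cite{HH06}. We also use the dyadic argument for triangular
truncation (see \cite{KP70}) and a random submatrix estimate of the kind
studied in \cite{RV07}. The fact that a worst-case configuration of the
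$p$-spin model creates some strong pair interactions was noted in
\cite{AJKPV24,Lee23}.

\section{Preliminaries}

Throughout, $\ell$ is an integer that is at least a sufficiently large absolute
constant $\ell_0$.

\subsection{Model of computation}\label{s:model}

We use a parallel random access machine with exact real arithmetic. Elementary
functions and the Gaussian distribution function have unit cost, as does a draw
from an explicit one-dimensional law. The only such laws we need are the
uniform and Gaussian laws, one fixed law from Lemma~\ref{l:noise}, and the laws
\eqref{e:w}, whose distribution functions have a closed form.

A query returns the value of the polynomial $H$ at a point of $\R^n$. By
multilinearity, a first or second partial derivative costs at most four
queries. For bounded degree no oracle is needed. An algorithm that fails
returns an arbitrary output, and this is counted in its TV error.

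\subsection{Glauber dynamics and functional inequalities}

A step of Glauber dynamics picks a uniform site $i$. It sets $x_i=1$ with
probability $(1+e^{-2\partial_iH(x)})^{-1}$, and $x_i=-1$ otherwise. The
measure $\mu$ satisfies \textbf{$C$-approximate tensorization of entropy} if
$\Ent_\mu f\le C\sum_i\E_\mu\Ent_{\mu(\cdot|x_{\sim i})}f$ for all $f\ge0$. In
that case each step contracts the KL-divergence from $\mu$ by a factor
$1-\frac1{Cn}$; see \cite[Section 2]{Lee23}.

\begin{lem}\label{l:mix}
Suppose that $\mu\propto e^H$ satisfies $C$-approximate tensorization of
entropy and that $|H(x)-\an{h,x}|\le Bn$ on $\Bn$. Start Glauber dynamics at a
maximiser $x_0$ of $\an{h,x}$. After $Cn\ln((2B+1)n/\ep^2)$ or more steps, its
law is within TV distance $\ep$ of $\mu$.
\end{lem}
\begin{proof}
The initial divergence is $\ln(1/\mu(x_0))\le(2B+\ln2)n$. Apply the contraction
and Pinsker's inequality.
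\end{proof}

\begin{thm}[\cite{BL76,OV00,BL00}]\label{t:slc}
Let $a>0$, and let $\pi\propto e^{-U}$ be a density on a convex subset of
$\R^d$ such that $U(z)-\frac a2\ve z^2$ is convex. Then
$\Cov(\pi)\preceq a^{-1}I$. Moreover, every probability measure $\pi'$
satisfies $W_2^2(\pi',\pi)\le\frac2a\KL(\pi'\|\pi)$, where $W_2$ is the
quadratic Wasserstein distance.
\end{thm}

\subsection{Concentration inequalities}

\begin{lem}\label{l:tail}
Let $X\in\R^d$ satisfy $\E e^{\an{\lambda,X}}\le e^{\kappa\ve\lambda^2/2}$ for
all $\lambda$. Then $\Pj(\ve X>t)\le2^{d/2}e^{-t^2/(4\kappa)}$.
\end{lem}
\begin{proof}
Averaging over $\lambda\sim\cN(0,I/(2\kappa))$ gives
$\E e^{\ve X^2/(4\kappa)}\le2^{d/2}$. Apply Markov's inequality.
\end{proof}

We use the matrix Chernoff bound \cite[Theorem 1.1]{Tro12} in the following
weakened form.

\begin{thm}\label{t:chernoff}
Let $X_j$ be independent positive semi-definite matrices of dimension at most
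$n$ with $\ve{X_j}\le B$. With probability at least $1-ne^{-t}$, we have
$\ve{\sum_jX_j}\le2\ve{\sum_j\E X_j}+Bt$.
\end{thm}

\subsection{Additional notation}

For a real $q$-linear form $T$, let $\ve T$ be the supremum of
$|T(y_1,\dots,y_q)|$ over real unit vectors. If $T$ is symmetric, Banach's
theorem \cite{Ban38} states that
\begin{equation}\label{e:banach}
\ve T=\sup_{\ve y=1}|T(y,\dots,y)|.
\end{equation}
We regard $T(y_1,\dots,y_{q-1},\cdot)$ as a vector. A real matrix has the same
operator norm over $\R$ and over $\CC$.

\section{Weak polynomial interactions can be linearised}\label{s:hs}

We first describe the base measures that we allow.

\begin{df}
Let $\nu$ be a probability measure on $\R^d$ with finite Laplace transform. Its
\textbf{tilts} are the measures
$\nu_{\alpha,\theta}(dv)\propto e^{\an{\theta,v}-\alpha\ve v^2/2}\nu(dv)$ for
$\alpha\in[0,1]$ and $\theta\in\R^d$. For $\kappa\ge1$, we call $\nu$
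\textbf{$\kappa$-tame} if, for all such $\alpha$ and $\theta$,
\[
\Cov(\nu_{\alpha,\theta})\preceq\kappa I
\qquad\text{and}\qquad
\ve{\E_{\nu_{\alpha,0}}v}^2\le\kappa d .
\]
\end{df}

For example, every product measure on $\{\pm1\}^d$ is $1$-tame.

\begin{thm}\label{t:core}
Let $\nu$ be $\kappa$-tame on $\R^d$, let $m$ be an integer with
$8\le m\le\ell$, and suppose that
\begin{equation}\label{e:R}
2^{11}\kappa m(d+\ell)\le R^2\le\min\{\ell^m,e^\ell\}.
\end{equation}
Let $F$ be a real polynomial of degree at most $D$, with no constant or linear
part, such that
\begin{equation}\label{e:weak}
|F(v)|\le R^2\quad\text{for all }v\in\CC^d\text{ with }
\ve v\le6\ell m\sqrt\kappa\,R .
\end{equation}
Then the output of Algorithm~\ref{a:hs} is within TV distance $e^{-\ell}$ of
\[
\mu_F(dv)\propto\one\{\ve v\le R/2\}\,e^{F(v)}\nu(dv).
\]
The algorithm draws $O(\ell^2)$ samples from tilts of $\nu$. It makes
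$O(\ell^5)$ rounds of at most $D(4m)^m$ evaluations of $F$ or $\nabla F$. Its
other computations take time $\poly(\ell,\log D)$ on $d(4m)^m\poly(m,D)$
processors.
\end{thm}

For the rest of this section we assume these hypotheses and set
\[
\sigma^2=8\kappa m,\qquad
\cB=\{z=(z_1,\dots,z_m)\in(\R^d)^m:\ \ve{z_j}\le R\text{ for all }j\}.
\]

\subsection{A higher-order Hubbard--Stratonovich transform}

The density of $\cN(v+\sigma^2a,\sigma^2I)$ with respect to $\cN(v,\sigma^2I)$ is
\begin{equation}\label{e:shift}
z\mapsto\exp\Big(\an{z-v,a}-\frac{\sigma^2}2\ve a^2\Big).
\end{equation}
So if the Hamiltonian contains $\an{v,a}$, adjoining such a variable $z$ turns
this into $\an{z,a}-\frac{\sigma^2}2\ve a^2$. This remains valid when $a$
depends on $v$ and on earlier auxiliary variables. The next lemma iterates the
observation.

\begin{lem}\label{l:hs}
There are polynomial maps $a_j=a_j(v,z_1,\dots,z_{j-1})\in\R^d$ for
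$1\le j\le m$, and polynomials $V(z)$ and $E(v,z)$, such that
\begin{equation}\label{e:identity}
F(v)+\sum_{j=1}^m\Big(\an{z_j-v,a_j}-\frac{\sigma^2}2\ve{a_j}^2\Big)=V(z)+E(v,z).
\end{equation}
For $\ve v\le R$ and $z\in\cB$ they satisfy
\begin{equation}\label{e:bounds}
\sigma^2\ve{a_j}\le\frac R8,\qquad
\ve{\nabla^2V(z)}\le\frac1{8\sigma^2},\qquad
|E(v,z)|\le1 .
\end{equation}
Each of them can be evaluated with $O(m)$ rounds of at most $D(4m)^m$
evaluations of $F$ or $\nabla F$, and with further time $\poly(\ell,\log D)$ on
$d(4m)^m\poly(m,D)$ processors.
\end{lem}

\begin{proof}
Write $F=\sum_{q=2}^DF_q$, where $F_q(v)=T_q(v,\dots,v)$ and $T_q$ is a
symmetric $q$-linear form. Put
\[
\delta=\frac1{6\ell m\sqrt\kappa},\qquad\rho=\frac1{2\sqrt m},
\qquad\text{so that}\quad\sigma\delta\le\frac\rho\ell .
\]
For a real unit vector $v$, apply Cauchy's estimate to $t\mapsto F(tv)$ on the
disc $|t|\le R/\delta$. By \eqref{e:weak} and \eqref{e:banach},
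\begin{equation}\label{e:Tq}
\ve{T_q}\le\delta^qR^{2-q}.
\end{equation}

\medskip\noindent\textbf{Terms.}
A \emph{term} $\tau$ is a finite tree with at least one internal vertex, in
which each leaf is labelled by one of $v,z_1,\dots,z_m$. Its \emph{size}
$|\tau|$ is the sum of the degrees of its internal vertices. Thus it has at
most $|\tau|$ leaves, and its number $b$ of internal vertices is at most
$|\tau|/2$. To define its value $\val(\tau)$, put $T_q$ at each internal vertex
of degree $q$ and the indicated vector at each leaf. Then contract along all
edges and multiply by $(-\sigma^2/2)^{b-1}$.

The value is multilinear in the vectors at the leaves. Root the tree at a leaf
and contract towards the root. By \eqref{e:Tq}, a vertex of degree $q$ that
receives vectors of norms at most $c_1R,\dots,c_{q-1}R$ passes on a vector of
norm at most $\delta^qc_1\cdots c_{q-1}R$. Also
$(\sigma^2/2)^{b-1}\le\sigma^{|\tau|-2}$. Hence, with arbitrary real vectors of
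norm at most $R$ at the leaves,
\begin{equation}\label{e:term}
|\val(\tau)|\le\frac{R^2}{\sigma^2}(\sigma\delta)^{|\tau|}
\le\frac{R^2}{\sigma^2}\Big(\frac\rho\ell\Big)^{|\tau|}.
\end{equation}

\medskip\noindent\textbf{Construction.}
Call a term \emph{active} if it has size at most $m$ and has a leaf labelled
$v$. In each active term, mark one such leaf by a fixed rule. Write
$\val(\tau)=\an{v,\tau^\circ}$, where the vector $\tau^\circ$ is obtained by
leaving the marked leaf uncontracted.

We build lists of terms $\cT_0,\dots,\cT_m$, with repetitions allowed. The list
$\cT_0$ has one star with $q$ leaves labelled $v$ for each $2\le q\le D$. Its
values sum to $F(v)$. Given $\cT_{j-1}$, set
\[
a_j=\sum_{\tau\in\cT_{j-1}\text{ active}}\tau^\circ ,
\]
and let $\cT_j$ consist of the following.
\begin{enumerate}
\item Every inactive term of $\cT_{j-1}$.
\item Every active term of $\cT_{j-1}$, with its marked leaf relabelled $z_j$.
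\item One new term for each ordered pair $(\tau,\tau')$ of active terms of
$\cT_{j-1}$, including $\tau=\tau'$. To form it, take disjoint copies of the
two trees, delete the marked leaves, and join their neighbours by an edge. It
has size $|\tau|+|\tau'|$ and value
$-\frac{\sigma^2}2\an{\tau^\circ,\tau'^\circ}$.
\end{enumerate}
The list $\cT_{j-1}$ involves only $v,z_1,\dots,z_{j-1}$, and hence so does
$a_j$. Passing from $\cT_{j-1}$ to $\cT_j$ adds exactly
$\an{z_j-v,a_j}-\frac{\sigma^2}2\ve{a_j}^2$ to the sum of the values. So the
values in $\cT_m$ sum to the left side of \eqref{e:identity}.

We claim that an active term $\tau\in\cT_j$ has at most $|\tau|-j$ leaves
labelled $v$. This holds for $j=0$. It is preserved by rule 2. A term produced
by rule 3 has at most $|\tau|+|\tau'|-2j$ such leaves, so the claim follows by
induction. In particular $\cT_m$ has no active terms. Let $V$ be the sum of the
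values of its terms of size at most $m$, and let $E$ be the sum of the others.
Then $V$ does not depend on $v$, and \eqref{e:identity} holds.

\medskip\noindent\textbf{Bounds.}
Let $M_j=\sum_{\tau\in\cT_j}\rho^{|\tau|}$. Then
$M_0\le\rho^2/(1-\rho)\le\frac1{2m}$ and $M_j\le M_{j-1}+M_{j-1}^2$. The latter
gives $1/M_j\ge1/M_{j-1}-1$, so
\begin{equation}\label{e:count}
M_j\le\frac1m\le\frac18\qquad(0\le j\le m).
\end{equation}
Let $\ve v\le R$ and $z\in\cB$. Maximising \eqref{e:term} over the vector at
the marked leaf gives $\sigma^2\ve{\tau^\circ}\le R\rho^{|\tau|}$. Therefore
$\sigma^2\ve{a_j}\le RM_{j-1}\le R/8$.

The second derivative of $\val(\tau)$ in a direction $(\xi_1,\dots,\xi_m)$ of
norm one is a sum over at most $|\tau|^2$ ordered pairs of leaves. In each
summand, two leaves carry vectors of norm at most one. By \eqref{e:term}, the
derivative is at most
$\sigma^{-2}|\tau|^2(\rho/\ell)^{|\tau|}\le\sigma^{-2}\rho^{|\tau|}$ in
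absolute value. Hence $\ve{\nabla^2V}\le\sigma^{-2}M_m\le1/(8\sigma^2)$.
Finally, every term of $E$ has size greater than $m$, so
$|E|\le R^2\ell^{-m}M_m\le1$ by \eqref{e:R}.

\medskip\noindent\textbf{Evaluation.}
Only terms of size at most $m$ are needed for $a_j$ and $V$, and $E$ is then
computed from \eqref{e:identity}. By \eqref{e:count}, each list has at most
$\rho^{-m}=(2\sqrt m)^m$ such terms. There are thus at most $(4m)^m$ pairs to
inspect when building the next list. We contract all the terms in parallel, one
internal vertex per round, using the polarisation identity
\[
T_q(y_1,\dots,y_{q-1},\cdot)=\frac1{2^{q-1}q!}\sum_{s\in\{\pm1\}^{q-1}}
s_1\cdots s_{q-1}\,\nabla F_q\Big(\sum_is_iy_i\Big).
\]
The vector $\nabla F_q(y)$ is the coefficient of $t^{q-1}$ in $\nabla F(ty)$,
so interpolation recovers it from $D$ evaluations of $\nabla F$. As $q\le m$, a
round uses at most $D2^m(2\sqrt m)^m\le D(4m)^m$ evaluations. The slack in this
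inequality allows all the $a_j$ and $V$ to be evaluated together when $E$ is
needed. The remaining work consists of parallel sums and the computation of the
interpolation weights.
\end{proof}

\subsection{Analysis of the auxiliary variable sampler}

Let $Q(z|v)$ be the density of the vector obtained by drawing
$z_j\sim\cN(v+\sigma^2a_j,\sigma^2I)$ for $j=1,\dots,m$ in turn. By
\eqref{e:shift} and \eqref{e:identity},
\begin{equation}\label{e:joint}
e^{F(v)}Q(z|v)=(2\pi\sigma^2)^{-md/2}
\exp\Big(-\sum_{j=1}^m\frac{\ve{z_j-v}^2}{2\sigma^2}+V(z)+E(v,z)\Big).
\end{equation}
Dropping $E$ and restricting to $\cB$ defines a probability measure
\[
\pi(dv,dz)\propto\one\{z\in\cB\}
\exp\Big(-\sum_{j=1}^m\frac{\ve{z_j-v}^2}{2\sigma^2}+V(z)\Big)\,\nu(dv)\,dz .
\]
With $\alpha=m/\sigma^2\le1$ and $\theta(z)=\sigma^{-2}\sum_jz_j$, its
conditional laws are
\begin{equation}\label{e:cond}
\pi(dv|z)=\nu_{\alpha,\theta(z)}(dv),\qquad
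\pi(dz|v)\propto\one\{z\in\cB\}\,e^{-E(v,z)}Q(z|v)\,dz .
\end{equation}
Algorithm~\ref{a:hs} runs the Gibbs sampler for $\pi$, and then restores the
factor $e^E$ by rejection.

\begin{algorithm}[ht]
\caption{Auxiliary variable sampler}\label{a:hs}
\begin{algorithmic}[1]
\State \textbf{Input:} $\nu$, $F$, $\kappa$, $R$, $m$, $\ell$.
\For{$24\ell$ independent attempts}
  \State Set $z\gets0$.
  \For{$8\ell$ iterations}
    \State Draw $v\sim\nu_{\alpha,\theta(z)}$. Fail if $\ve v>R/2$.
    \State Propose $z\sim Q(\cdot|v)$ and accept with probability
      $\one\{z\in\cB\}e^{-E(v,z)-1}$.
    \State Repeat the previous line until acceptance. Fail after $24\ell$ rejections.
  \EndFor
  \State With probability $e^{E(v,z)-1}$, \textbf{output} $v$ and stop.
\EndFor
\State Fail.
\end{algorithmic}
\end{algorithm}

\begin{lem}\label{l:exit}
If $z\in\cB$, then $\nu_{\alpha,\theta(z)}(\ve v>R/2)\le e^{-3\ell}$. If
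$\ve v\le R/2$, then $Q(\cB|v)\ge1-e^{-3\ell}$.
\end{lem}
\begin{proof}
Let $\Psi(\theta)=\ln\int e^{\an{\theta,v}-\alpha\ve v^2/2}\nu(dv)$. Its
gradient is the mean of $\nu_{\alpha,\theta}$, and tameness gives
$0\preceq\nabla^2\Psi\preceq\kappa I$. For $z\in\cB$ we have
$\ve{\theta(z)}\le R/(8\kappa)$, so the mean has norm at most
$\sqrt{\kappa d}+R/8\le R/4$. The bound on $\nabla^2\Psi$ also shows that
Lemma~\ref{l:tail} applies to the centred vector. So the first probability is
at most $2^{d/2}e^{-R^2/(64\kappa)}\le e^{-3\ell}$, by \eqref{e:R}.

For the second claim, write $z_j=v+\sigma^2a_j+\sigma g_j$ with standard
Gaussian vectors $g_j$. If $\ve{\sigma g_j}\le R/4$ for all $j$, then
\eqref{e:bounds} and induction on $j$ give $\ve{z_j}\le R/2+R/8+R/4\le R$. This
condition fails with probability at most
$m2^{d/2}e^{-R^2/(512\kappa m)}\le\ell e^{-4\ell}\le e^{-3\ell}$.
\end{proof}

\begin{lem}\label{l:gibbs}
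Let $z^{(0)}=0$. For $t\ge1$ draw $v^{(t)}\sim\pi(\cdot|z^{(t-1)})$ and then
$z^{(t)}\sim\pi(\cdot|v^{(t)})$. The law of $(v^{(8\ell)},z^{(8\ell)})$ is
within TV distance $e^{-3\ell}$ of $\pi$.
\end{lem}
\begin{proof}
The map $\theta$ is linear and satisfies
$\kappa\ve{\theta(z)}^2\le\kappa m\sigma^{-4}\ve z^2=\ve z^2/(8\sigma^2)$. The
$z$-marginal $\pi_z$ has density proportional to $e^{-U}$ on the convex set
$\cB$, where
\[
U(z)=\frac{\ve z^2}{2\sigma^2}-V(z)-\Psi(\theta(z)),\qquad
\nabla^2U\succeq\frac{1-\frac18-\frac18}{\sigma^2}I\succeq\frac1{2\sigma^2}I .
\]
Theorem~\ref{t:slc} gives $W_2^2(\cdot,\pi_z)\le4\sigma^2\KL(\cdot\|\pi_z)$.
The KL-divergence between two tilts is a Bregman divergence of $\Psi$, so
\[
\KL(\nu_{\alpha,\theta(z)}\|\nu_{\alpha,\theta(z')})
\le\frac\kappa2\ve{\theta(z-z')}^2\le\frac{\ve{z-z'}^2}{16\sigma^2}.
\]
Let $d_t$ be the KL-divergence of the law of $(v^{(t)},z^{(t)})$ from $\pi$.
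Since $z^{(t)}$ is drawn from the correct conditional law, $d_t$ equals the
divergence between the $v$-marginals. Couple $z^{(t)}$ optimally with $\pi_z$
and use the joint convexity of the KL-divergence. This gives
\[
d_{t+1}\le\frac{W_2^2(\mathrm{Law}(z^{(t)}),\pi_z)}{16\sigma^2}.
\]
For $t=0$ the right side is at most $mR^2/(16\sigma^2)\le e^\ell$. For $t\ge1$
it is at most $d_t/4$. Thus $d_{8\ell}\le e^{-6\ell}$, and Pinsker's inequality
finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:core}]
Suppose $\ve v\le R/2$. By \eqref{e:bounds} and Lemma~\ref{l:exit}, a proposal
for $z$ is accepted with probability at least $e^{-2}(1-e^{-3\ell})\ge\frac18$.
By \eqref{e:cond}, an accepted proposal has law $\pi(\cdot|v)$. The probability
of $24\ell$ rejections is at most $e^{-3\ell}$. Using Lemma~\ref{l:exit} again,
each attempt agrees with the chain in Lemma~\ref{l:gibbs} except with
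probability $16\ell e^{-3\ell}$.

At a total cost of $O(\ell^2e^{-3\ell})$ in TV distance, we may therefore
replace the attempts by independent draws from $\pi$, each accepted with
probability $\one\{\ve v\le R/2\}e^{E(v,z)-1}$. Each draw is again accepted
with probability at least $\frac18$, so all are rejected with probability at
most $e^{-3\ell}$. By \eqref{e:joint}, an accepted pair has the law
$\mu_F(dv)Q(z|v)\,dz$ conditioned on $z\in\cB$. This event has probability at
least $1-e^{-3\ell}$ by Lemma~\ref{l:exit}. The total error is
$O(\ell^2e^{-3\ell})\le e^{-\ell}$.

There are $O(\ell^3)$ proposals. Each evaluates $a_1,\dots,a_m$ in turn and
then $E$, which takes $O(m^2)$ rounds by Lemma~\ref{l:hs}. This gives the
stated cost.
\end{proof}

\section{Parallel simulation of Glauber dynamics}\label{s:sim}

Let $H$ be $L$-regular. Take $\gamma=2$ for the first assertion of
Theorem~\ref{t:main}, and the given $\gamma$ for the second. Set
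\begin{equation}\label{e:params}
\ell=\max\Big\{\ell_0,\Big\lceil\ln\frac{6nN}\ep\Big\rceil^{\lceil2/\gamma\rceil}\Big\},
\qquad
m=\max\Big\{8,\Big\lceil\frac{\ln n}{\ln\ell}\Big\rceil\Big\},
\qquad
k=\Big\lfloor\frac n{L^2\ell^{30}}\Big\rfloor .
\end{equation}
Then $m\le\ell$ and $n\le\min\{\ell^m,e^\ell\}$. Until
Section~\ref{s:analysis} we assume $k\ge\ell$ and study one iteration of
Algorithm~\ref{a:main}, which we call a \emph{window}.

Let $x$ be the state at the start of the window, and let $J=\nabla^2H(x)$. Let
$K$ be obtained from $J$ by setting to zero all entries of absolute value
greater than $\ell^{-12}$. The sites $i_t$ and the number $k'$ are as in the
algorithm. A \emph{cluster} is a component of the graph from
line~\ref{st:graph}, restricted to $\{0,\dots,k'-1\}$. Clusters have at most
$m$ elements. In particular, no site occurs more than $m$ times in the first
$k'$ steps.

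\subsection{A window as a polynomial perturbation}

A Glauber update with local field $\phi$ produces the spin $\sgn(\phi+\Xi)$,
where $\Xi$ has distribution function $(1+e^{-2a})^{-1}$. We split $\Xi$ into
three parts. A Gaussian part will make the likelihood ratio the exponential of
a polynomial, a Laplace part will make the base measure tame, and the rest is
drawn in advance.

Let $\Lambda$ have density $e^{-2|a|}$. Its distribution function is
$\Gamma(a)=\frac12e^{2a}$ for $a\le0$ and $\Gamma(a)=1-\frac12e^{-2a}$ for
$a\ge0$. Note that $\ln\Gamma$ is concave and $2$-Lipschitz.

\begin{lem}\label{l:noise}
There is an explicit random variable $\zeta$ such that $\zeta+Z/\ell+\Lambda$
is within TV distance $e^{-\ell}$ of $\Xi$, where $Z\sim\cN(0,1)$ and the three
summands are independent.
\end{lem}
\begin{proof}
The characteristic function of $\Xi$ is
\[
\frac{\pi t/2}{\sinh(\pi t/2)}=\prod_{j\ge1}\Big(1+\frac{t^2}{4j^2}\Big)^{-1}.
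\]
The first factor is the characteristic function of $\Lambda$. The product of
the others is $\E e^{-t^2S/2}$, where $S=\sum_{j\ge2}X_j/(2j^2)$ and the $X_j$
are independent standard exponentials. So $\Xi$ has the law of
$\Lambda+\sqrt S\,Z$. Given $S$, let
$\zeta\sim\cN(0,\max\{S-\ell^{-2},0\})$. The two laws in the statement agree
conditionally on $S\ge\ell^{-2}$, and
\[
\Pj(S<\ell^{-2})\le e^{1/2}\,\E e^{-\ell^2S/2}
=e^{1/2}\Big(1+\frac{\ell^2}4\Big)\frac{\pi\ell/2}{\sinh(\pi\ell/2)}
\le e^{-\ell}.\qedhere
\]
\end{proof}

Run the first $k'$ steps with independent noises $\zeta_t+Z_t/\ell+\Lambda_t$,
and condition on the sites and on the offsets $\zeta_t$. Let $y_t\in\{\pm1\}$
be the spin written at step $t$, and put $u_t=y_t-x_{i_t}$. Define a linear map
$\Pi_t$ by $(\Pi_tu)_i=u_s$ if $s$ is the last step before $t$ with $i_s=i$,
and $(\Pi_tu)_i=0$ if there is no such step. Then $\ve{\Pi_t}\le1$, and the
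state before step $t$ is $x+\Pi_tu$. Define
\begin{align*}
G(\xi)&=\nabla H(x+\xi)-\nabla H(x)-(J-K)\xi,\\
\psi_t(u)&=G(\Pi_tu)_{i_t},\\
f_t(u)&=\zeta_t+\partial_{i_t}H(x)+((J-K)\Pi_tu)_{i_t}.
\end{align*}
Thus $\zeta_t+\partial_{i_t}H(x+\Pi_tu)=f_t(u)+\psi_t(u)$, and the dynamics can
be written as
\begin{equation}\label{e:dyn}
w_t=Z_t+\ell\psi_t(u),\qquad y_t=\sgn\big(f_t(u)+w_t/\ell+\Lambda_t\big).
\end{equation}
Both $f_t$ and $\psi_t$ depend only on the $u_s$ with $s<t$.

Let $v=(u,w)\in\R^d$, where $d=2k'$. Let $\nu$ be the law of $v$ when $\psi$ is
replaced by zero in \eqref{e:dyn}. Writing $\varphi$ for the standard Gaussian
density,
\begin{equation}\label{e:nu}
\nu(u,dw)=\prod_{t<k'}\varphi(w_t)\,\Gamma\big(y_t(f_t(u)+w_t/\ell)\big)\,dw_t .
\end{equation}
In the law of $v$ under \eqref{e:dyn}, each $\varphi(w_t)$ is replaced by
$\varphi(w_t-\ell\psi_t(u))$. That law is therefore exactly $e^{F(v)}\nu(dv)$,
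where
\begin{equation}\label{e:F}
F(u,w)=\sum_{t<k'}\Big(\ell w_t\psi_t(u)-\frac{\ell^2}2\psi_t(u)^2\Big).
\end{equation}
This is a polynomial of degree at most $2\deg H$. It has no constant or linear
part, because $\psi(0)=0$.

\begin{lem}\label{l:tame}
The measure $\nu$ is $3m$-tame. Each of its tilts can be sampled in time
$\poly(m)$ on $k2^m\poly(m)$ processors.
\end{lem}
\begin{proof}
The function $f_t$ depends only on steps in the cluster of $t$. So $\nu$ and
all its tilts are products over clusters. Fix a tilt, and let $\theta_t$ be the
entry of $\theta$ that multiplies $w_t$. Given $u$, the $w_t$ are independent,
with densities proportional to
\begin{equation}\label{e:w}
w\mapsto e^{\theta_tw-(1+\alpha)w^2/2}\,\Gamma\big(y_t(f_t(u)+w/\ell)\big).
\end{equation}
Since $\ln\Gamma$ is concave, this law has variance at most $1$ by
Theorem~\ref{t:slc}. The derivative of its log-density has mean zero, and
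$\ln\Gamma$ is $2$-Lipschitz. Its mean is therefore within $2/\ell$ of
$\theta_t/(1+\alpha)$, a number that does not depend on $u$. So the
unconditional variance of $w_t$ is at most $1+4/\ell^2\le2$.

The variance of $u_t$ is at most $1$. Hence the covariance matrix is block
diagonal, and each block has trace at most $3m$. For $\theta=0$ we have
$|\E w_t|\le2/\ell$ and $|u_t|\le2$, so $\ve{\E v}^2\le5k'\le3md$. This proves
tameness.

To sample a cluster, enumerate its at most $2^m$ spin patterns. The weight of a
pattern is an explicit exponential times a product of integrals of
\eqref{e:w}. These integrals have closed forms in terms of the Gaussian
distribution function. Draw a pattern, and then draw each $w_t$ from \eqref{e:w}.
\end{proof}

\subsection{Concentration}

We now use the randomness of the sites. Put $\eta=k/n$, so that
$\eta L^2\le\ell^{-30}$. Each row of $J$ has norm at most $L$. So each row of
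$J-K$ has at most $L^2\ell^{24}$ nonzero entries, and their absolute values sum
to at most $L^2\ell^{12}$. As $J-K$ is symmetric, it follows that
$\ve K\le L+L^2\ell^{12}\le2L^2\ell^{12}$.

\begin{lem}\label{l:complete}
For every $x$, we have $k'=k$ with probability at least $\frac12$.
\end{lem}
\begin{proof}
If $k'<k$, the graph on the $k$ steps contains a tree with $m+1$ vertices.
Given the site of one step, another step is joined to it with probability at
most $2L^2\ell^{24}/n$. By Cayley's formula, the expected number of such trees
is at most
\[
\binom k{m+1}(m+1)^{m-1}\Big(\frac{2L^2\ell^{24}}n\Big)^m
\le ek\,(2e\ell^{-6})^m\le en\,\ell^{-5m}\le en^{-4}\le\frac12 .\qedhere
\]
\end{proof}

Each $\psi_t$ evaluates $G$ at a different point. To control them together, we
decompose time dyadically. For $1\le r<k$, let $2^j$ be the largest power of
two dividing $r$, and call $j$ the \emph{level} of $r$. Define
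\[
r^-=r-2^j,\qquad A_r=[r^-,r),\qquad B_r=[r,r+2^j)\cap[0,k),
\]
where the intervals consist of integers. There are at most $2\ell$ levels.
Within a level the $A_r$ are disjoint, and so are the $B_r$. The binary
expansion of $t$ shows that the intervals $A_r$ with $t\in B_r$ partition
$[0,t)$. Call the sequence of sites \emph{good} if
\[
\ve{(K_{i_ti_s})_{t\in B_r,\,s\in A_r}}\le\ell^{-10}\qquad\text{for all }1\le r<k .
\]

\begin{lem}\label{l:good}
For every $x$, the sites are good with probability at least $1-e^{-\ell}$.
\end{lem}
\begin{proof}
Fix $r$ and let $Y=(K_{i,i_s})_{i\in[n],\,s\in A_r}$. The columns of $Y$ are
independent uniformly chosen columns of $K$. They have norm at most $L$, and
their entries are at most $\ell^{-12}$ in absolute value. Apply
Theorem~\ref{t:chernoff} with $t=4\ell$ to $YY^\top$, and in dimension one to
the squared norm of each row. Except with probability $2ne^{-4\ell}$,
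\[
\ve Y^2\le2\eta\ve K^2+4\ell L^2,\qquad
\max_i\ve{Y_{i,\cdot}}^2\le2\eta L^2+4\ell^{-23}.
\]
Condition on such a $Y$. The sets $A_r$ and $B_r$ are disjoint, so the rows of
$X=(K_{i_ti_s})_{t\in B_r,\,s\in A_r}$ are independent uniformly chosen rows of
$Y$. Apply Theorem~\ref{t:chernoff} to $X^\top X$. Except with probability
$ne^{-4\ell}$,
\begin{align*}
\ve X^2&\le2\eta\ve Y^2+4\ell\max_i\ve{Y_{i,\cdot}}^2
\le4\eta^2\ve K^2+16\ell\eta L^2+16\ell^{-22}\\
&\le16(\ell^{-36}+\ell^{-29}+\ell^{-22})\le\ell^{-20}.
\end{align*}
A union bound over $r$ gives failure probability at most
$3n^2e^{-4\ell}\le e^{-\ell}$.
\end{proof}

\begin{lem}\label{l:psi}
If the sites are good, then $\ve{\psi(u)}\le\ell^{-8}\ve u$ for all
$u\in\CC^{k'}$ with $\ve u\le\ell^5\sqrt k$.
\end{lem}
\begin{proof}
The Jacobian of $G$ at $\xi$ is $K+\nabla^2H(x+\xi)-\nabla^2H(x)$. We have
$\ell^5\sqrt k\le\ell^{-10}\sqrt n/L$. So by regularity, the Jacobian is within
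$\ell^{-10}$ of $K$ on the complex ball of radius $\ell^5\sqrt k$. For
$1\le r<k'$ put $\xi_r=\Pi_ru-\Pi_{r^-}u$. Integrating along a segment in this
ball gives
\[
G(\Pi_ru)-G(\Pi_{r^-}u)=K\xi_r+e_r,\qquad\ve{e_r}\le\ell^{-10}\ve{\xi_r}.
\]
Since $G(\Pi_0u)=G(0)=0$, telescoping gives
\begin{equation}\label{e:tele}
\psi_t(u)=\sum_{r:\,t\in B_r}(K\xi_r+e_r)_{i_t}\qquad(t<k').
\end{equation}
The vector $\xi_r$ is supported on $\{i_s:s\in A_r\}$. Choose one step of $A_r$
for each of these sites. Then $((K\xi_r)_{i_t})_{t\in B_r}$ is the image under
$(K_{i_ti_s})_{t\in B_r,\,s\in A_r}$ of a vector of norm $\ve{\xi_r}$. Also, no
site occurs more than $m$ times before step $k'$. Hence
\begin{equation}\label{e:block}
\Big(\sum_{t\in B_r,\ t<k'}|(K\xi_r+e_r)_{i_t}|^2\Big)^{1/2}
\le(1+\sqrt m)\,\ell^{-10}\ve{\xi_r}.
\end{equation}

If site $i$ occurs in $A_r$, then $(\xi_r)_i=u_s-u_{s'}$. Here $s$ is its last
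occurrence in $A_r$ and $s'$ is its last occurrence before $A_r$, with
$u_{s'}=0$ if there is none. Within one level, a step appears at most once as
$s$. It also appears at most once as $s'$, since the next occurrence of its
site must lie in $A_r$. So $\sum_r\ve{\xi_r}^2\le4\ve u^2$ on each level.

The $B_r$ within a level are disjoint. By \eqref{e:block}, each level thus
contributes to \eqref{e:tele} a vector of norm at most
$2(1+\sqrt m)\ell^{-10}\ve u$. Summing over the levels gives
$\ve{\psi(u)}\le4(1+\sqrt m)\ell^{-9}\ve u\le\ell^{-8}\ve u$.
\end{proof}

\subsection{Analysis of the parallel simulation}\label{s:analysis}

\begin{lem}\label{l:window}
Suppose that $k\ge\ell$ and the sites are good. For any offsets, the pair
$(u,w)$ computed in Algorithm~\ref{a:main} is within TV distance $2e^{-\ell}$
of the pair defined by \eqref{e:dyn}.
\end{lem}
\begin{proof}
We check the hypotheses of Theorem~\ref{t:core} with $\kappa=3m$ and
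$R=\ell^2\sqrt k$. Tameness is Lemma~\ref{l:tame}. Since $d+\ell\le3k$,
\[
2^{11}\kappa m(d+\ell)\le9\cdot2^{11}\ell^2k\le R^2\le n\le\min\{\ell^m,e^\ell\},
\]
which is \eqref{e:R}. Next, $6\ell m\sqrt\kappa R\le\ell^3R=\ell^5\sqrt k$. For
complex $v$ with $\ve v\le\ell^3R$, Lemma~\ref{l:psi} and \eqref{e:F} give
\[
|F(v)|\le\big(\ell^{-7}+\tfrac12\ell^{-14}\big)\ve v^2\le R^2,
\]
which is \eqref{e:weak}. So the output is within $e^{-\ell}$ of $e^F\nu$
conditioned on $\ve v\le R/2$.

It remains to remove the conditioning. Under \eqref{e:dyn} we have
$\ve u\le2\sqrt k$, and hence $\ve w\le\ve Z+2\sqrt k$ by Lemma~\ref{l:psi}. By
Lemma~\ref{l:tail}, $\ve Z\le4\sqrt k$ except with probability
$2^{k/2}e^{-4k}\le e^{-\ell}$. Outside this event, $\ve v\le8\sqrt k\le R/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
If $k<\ell$, then $n<L^2\ell^{31}$. So $N\le\ell^{31}L^2N/n$, and the
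sequential simulation meets the claimed bounds. Assume now that $k\ge\ell$.

\medskip\noindent\textbf{Accuracy.}
Consider an ideal version of the algorithm, which performs exact Glauber
updates in each window and has no limit on the number of windows. Given $x$,
the number $\min\{k'+1,k\}$ of steps in a window is a stopping time for the
sequence of sites. Indeed, it is the first time that a component has more than
$m$ elements, truncated at $k$. Discarding the unused sites thus introduces no
bias, and the ideal algorithm produces an exact Glauber trajectory.

By Lemma~\ref{l:complete}, each window makes $k$ steps with conditional
probability at least $\frac12$. By comparison with a binomial variable and
Hoeffding's inequality, more than $8(\lceil N/k\rceil+\ell)$ windows are needed
with probability at most $e^{-\ell}$.

By Lemmas~\ref{l:noise}, \ref{l:good} and \ref{l:window}, an actual and an
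ideal window from the same state can be coupled to agree except with
probability $(k+3)e^{-\ell}\le4ne^{-\ell}$. There are at most $N$ windows, so
the total error is at most $5nNe^{-\ell}\le\ep$. The algorithm never needs to
test whether the sites are good. When they are not, we truncate any acceptance
probability at one, and the outcome is covered by this error bound.

\medskip\noindent\textbf{Time and processors.}
There are $O(\ell+\ell^{30}L^2N/n)$ windows. In each, $k'$ is found by binary
search and a parallel connected components algorithm on $O(n^2)$ processors. An
evaluation of $F$ and $\nabla F$ needs the $k'$ values $\psi_t(u)$ and their
partial derivatives. These come from at most $k$ first and $k^2$ second partial
derivatives of $H$ at the points $x+\Pi_tu$, all computed in parallel. By
Theorem~\ref{t:core} and Lemma~\ref{l:tame}, a window takes time $\poly(\ell)$.
This proves the time bound.

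For $n\ge3$ we have $\ell\ge(\ln n)^{2/\gamma}$, so
$m\le9+\gamma\ln n/(2\ln\ln n)$. Therefore
\[
(4m)^m\poly(m)\le n^{\gamma/2+o(1)},
\]
uniformly in $N$ and $\ep$. As $\deg F\le2n$, the number of processors is
$\poly(n)$. Now let $H$ have degree at most $P$ and be given by its
coefficients. A first partial derivative costs $O(n^{P-1})$ operations, and a
second one costs $O(n^{P-2})$, both in logarithmic time. So $J$, $F$ and
$\nabla F$ can each be computed on $O(n^P)$ processors. As $\deg F\le2P$, a
total of $n^{P+\gamma/2+o(1)}=O(n^{P+\gamma})$ processors suffices.
\end{proof}

\section{Parallel sampling for $p$-spin and Ising models}

\subsection{Regularity of the $p$-spin Hamiltonian}

The next lemma follows from the usual net bound on the norm of a Gaussian tensor.

\begin{lem}\label{l:regular}
Suppose that $\sum_p\beta_p\varrho^p\le B$ with $\varrho>1$. There is
$L=L(\varrho,B)$ such that the following holds with probability at least
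$1-e^{-n}$. For every $h$, the polynomial $H=H_{\beta,g,h}$ is $L$-regular and
satisfies $|H(x)-\an{h,x}|\le Ln$ on $\Bn$.
\end{lem}
\begin{proof}
Let $H_p$ be the part of degree $p\ge2$, and let $T_p$ be its symmetric
$p$-linear form. For a real unit vector $y$, the variable $H_p(y)$ is a centred
Gaussian with variance
\[
\beta_p^2n^{1-p}\,p!\sum_{i_1<\dots<i_p}y_{i_1}^2\cdots y_{i_p}^2
\le\beta_p^2n^{1-p}.
\]
So $|H_p(y)|>4\beta_p\sqrt{\ln p}\,n^{1-p/2}$ with probability at most
$2p^{-8n}$. Take a $\frac1{2p}$-net of the unit sphere with at most
$(1+4p)^n\le p^{4n}$ points. On the sphere $H_p$ is $p\ve{T_p}$-Lipschitz. By
\eqref{e:banach}, $\ve{T_p}$ is therefore at most twice the maximum of $|H_p|$
on the net. Except with probability $2\sum_{p\ge2}p^{-4n}\le e^{-n}$, we get
\[
\ve{T_p}\le8\beta_p\sqrt{\ln p}\;n^{1-p/2}\qquad\text{for all }p\ge2 .
\]
Note that $\nabla^2H_p(x)=p(p-1)T_p(x,\dots,x,\cdot,\cdot)$. So for $x\in\Bn$,
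\[
|H(x)-\an{h,x}|\le8n\sum_p\beta_p\sqrt{\ln p},\qquad
\ve{\nabla^2H(x)}\le8\sum_pp^2\beta_p\sqrt{\ln p}.
\]
For $y\in\CC^n$ put $a=\sqrt2\ve y/\sqrt n$, so that
$\ve{\operatorname{Re}y}+\ve{\operatorname{Im}y}\le a\sqrt n$. Expanding
multilinearly in $x$, $\operatorname{Re}y$ and $\operatorname{Im}y$ gives
\[
\ve{\nabla^2H(x+y)-\nabla^2H(x)}
\le8\sum_pp^2\beta_p\sqrt{\ln p}\,\big((1+a)^{p-2}-1\big)
\le8a\sum_pp^3\beta_p\sqrt{\ln p}\,(1+a)^p .
\]
When $1+a\le\sqrt\varrho$, all these sums are $O_\varrho(B)$. The lemma follows
by taking $L$ large enough.
\end{proof}

\subsection{Analysis of the samplers}

We use the following known results. The mixing time is the number of steps
needed to reach TV distance $\frac14$ from the worst starting state.

\begin{thm}\label{t:known}
\leavevmode
\begin{enumerate}
\item[(a)] \textup{(\cite{AJKPV24}, building on \cite{ABXY24}; in this form
\cite[Theorem 5.1]{Lee23}.)} Under the hypotheses of Theorem~\ref{t:pspin}(2),
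with probability $1-e^{-\Omega(n)}$, the measure $\mu_{\beta,g,h}$ satisfies
approximate tensorization of entropy with a constant depending only on $D(\beta)$.
\item[(b)] \textup{(\cite[Theorem 4.1]{Lee23}, building on \cite{EKZ22,AJKPV22}.)}
If $0\preceq J\preceq(1-c)I$, then $\mu_{J,h}$ satisfies
$\frac1c$-approximate tensorization of entropy.
\item[(c)] With probability $1-o(1)$, Glauber dynamics for the SK model has
mixing time $O_\beta(n\ln n)$ if $\beta<\frac12$ and $h$ is arbitrary
\textup{\cite{Wan26}}, or if $\beta<1$ and $h=0$ \textup{\cite{Ope26}}.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem~\ref{t:pspin}]
Part 1 follows from Lemma~\ref{l:regular} and Theorem~\ref{t:main}. For part 2,
Lemma~\ref{l:regular} applies with $\varrho=\sqrt2$ and $B=D(\beta)$. By
Theorem~\ref{t:known}(a) and Lemma~\ref{l:mix}, Glauber dynamics from a
maximiser of $\an{h,x}$ is within $\ep/2$ of $\mu_{\beta,g,h}$ after
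$N=O_{D(\beta)}(n\ln(n/\ep))$ steps. Simulate these steps with error $\ep/2$
using Theorem~\ref{t:main}, and return the state after step $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ising}]
Deleting the diagonal of $J$ does not change the measure. It gives a
multilinear Hamiltonian whose Hessian is constant and has norm at most
$2\ve J$. This Hamiltonian is $(1+2\ve J)$-regular, so the first claim is
Theorem~\ref{t:main} with $P=2$. Case 1 follows from Theorem~\ref{t:known}(b)
and Lemma~\ref{l:mix}, as in the previous proof.

The SK model is \eqref{e:pspin} with $\beta_2=\beta/\sqrt2$ and all other
$\beta_p$ zero. By Lemma~\ref{l:regular}, it is $O(1)$-regular with probability
at least $1-e^{-n}$. A Markov chain is within $\ep/2$ of stationarity after
$\lceil\log_2(2/\ep)\rceil$ mixing times. By Theorem~\ref{t:known}(c), in cases
2 and 3 it therefore suffices to simulate $N=O_\beta(n\ln n\,\ln(2/\ep))$ steps
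with error $\ep/2$.
\end{proof}

\end{document}
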